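\documentclass[12pt,letterpaper]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[title]{appendix}
\usepackage{hyperref}

\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bbH}{\mathbb{H}}
\newcommand{\h}{\mathrm{h}}
\newcommand{\DKL}{\mathrm{D}_{\mathrm{KL}}}
\renewcommand{\Re}{\mathrm{Re}\,}
\renewcommand{\hat}{\widehat}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\supp}{supp}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\title{A Short Proof of Raghavan's Bound\\ for the Freiman-Ruzsa Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Suppose that a finite set $A$ in an abelian group satisfies $|A+A|\leq K|A|$, and put $d=\lceil 240\log(2K)\rceil$. We prove that $A$ lies in a union of $d^d$ translates of a convex coset progression of dimension at most $d$ and size at most $d^d|A|$. This contains Raghavan's bound for the Freiman-Ruzsa theorem, and removes a factor of $\log\log K$ from the dimension. Like his proof, ours has an entropy step and a Fourier step. However, it uses no Ruzsa calculus and no earlier Freiman-type theorem, and it quotes only textbook facts.
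\end{abstract}

\section{Introduction}

A finite nonempty subset $A$ of an abelian group $G$ has \textit{doubling at most $K$} if $|A+A|\leq K|A|$. Finite subgroups have doubling $1$, and the lattice points of a symmetric convex body in $\R^r$ have doubling $\exp(O(r))$. Convex coset progressions (Definition \ref{defprog}) combine these two examples. Extending work of Freiman \cite{Freiman} and Ruzsa \cite{Ruzsa94,Ruzsa99}, Green and Ruzsa \cite{GR} showed that they account for all sets of small doubling.

\begin{theorem}[Green-Ruzsa]\label{GRthm}
There is a function $f$ with the following property. Every set $A$ of doubling at most $K$ lies in a union of at most $e^{f(K)}$ translates of some convex coset progression $M$, where $\dim M\leq f(K)$ and $|M|\leq e^{f(K)}|A|$.
\end{theorem}

The Polynomial Freiman-Ruzsa conjecture predicts that $f(K)=O(\log(2K))$ is admissible. Green and Ruzsa obtained $f(K)=O(K^{4+o(1)})$. Sanders \cite{S12,S13}, incorporating a refinement of Konyagin, reduced this to $O(\log^{3+o(1)}(2K))$. Gowers, Green, Manners, and Tao \cite{GGMT1,GGMT2} then used entropy to settle the conjecture for groups of bounded torsion. By combining their ideas with those of Sanders, Raghavan \cite[Theorem 1.4]{Rag} came within a factor of $\log\log K$ of the conjecture in all abelian groups.

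\begin{theorem}[Raghavan]\label{Ragthm}
Theorem \ref{GRthm} holds with $f(K)=O(\log(3K)\log\log(3K))$.
\end{theorem}

Our purpose is to give a simpler proof of Theorem \ref{Ragthm}. The proof produces the following explicit form.

\begin{theorem}\label{main}
Let $A\subseteq G$ have doubling at most $K$, and put $d=\lceil 240\log(2K)\rceil$. Then there is a convex coset progression $M$, with $\dim M\leq d$ and $|M|\leq d^d|A|$, such that $A$ lies in a union of at most $d^d$ translates of $M$.
\end{theorem}

Theorem \ref{Ragthm} follows on taking $f(K)=d\log d$. The dimension bound $O(\log(2K))$ is smaller than the one in \cite{Rag}. Its order is optimal, as one sees from the boxes $\{1,\dots,N\}^r\subseteq\Z^r$ with $N$ large.

\subsection{Relation to Earlier Work}

The plan of the proof is Raghavan's. One minimizes an entropy functional to find a random variable on $A$ whose iterated sums grow slowly, and then builds a Bohr set from the large spectrum of one of these sums.

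The main simplification is in the first step. The functional in \cite{Rag}, modelled on that of \cite{GGMT1}, is a weighted sum of three entropic Ruzsa distances. Its minimizers are analyzed by an induction with error terms, which draws on five results: the entropic Ruzsa triangle inequality, the sum-difference inequality, the Kaimanovich-Vershik-Madiman inequality, a bound for the effect of conditioning on Ruzsa distance, and the classification of pairs at distance zero. Bounded $K$ is treated separately, by quoting the theorem of Sanders. We minimize a different functional, whose minimizers satisfy an inequality with no error term (Lemma \ref{monotone}). The growth estimate then comes from a linear recurrence, for every $K$, and none of the results just listed is needed.

The calculation behind Lemma \ref{monotone} is that of the fibring inequality of Green, Manners, and Tao \cite[Proposition 1.4]{GMT}. The way we use it is borrowed from Ball's convolution inequality in Brascamp-Lieb theory (see \cite[Lemma 6.1]{BCCT}), and is also in the spirit of Petridis's proof of Pl\"unnecke's inequality \cite{Pet}.

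Our second step is a shortened version of \cite[Section 4]{Rag}, which in turn follows \cite[Sections 9--11]{S13}. We take the spectrum at the fixed threshold $1/2$ instead of a threshold near $1$. Almost-periods then lie in the Bohr set by a one-line estimate, and no system of inequalities between parameters has to be solved. We also prove the passage from Bohr sets to progressions, which \cite{Rag} quotes from \cite{S13}. The saving in the dimension occurs there.

Like \cite{Rag}, we do not find a progression inside a bounded iterated sumset of $A$. For recent progress on that question, the Bogolyubov-Ruzsa problem, see \cite{Fei,HKL,PRS}.

\section{Notation and Outline of Proof}

\subsection{Definitions and Conventions}

From now on we fix a set $A\subseteq G$ of doubling at most $K$, and $U$ denotes a uniformly random element of $A$. Logarithms are natural. Random variables are finitely supported and, unless stated otherwise, $G$-valued. We write $p_X(x)=\P(X=x)$, and $\bbH(X)$ for the Shannon entropy of $X$. \textit{The summands in a sum of random variables are always taken to be independent}, and $nX$ is a sum of $n$ copies of $X$. The facts about entropy and the Fourier transform that we use are stated in Appendix \ref{facts}.

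\begin{definition}[Normalized Entropy]
We write $\h(X)=\bbH(X)-\log|A|$.
\end{definition}

Thus $\h(U)=0$, and $\h(X)\leq\log K$ whenever $X$ is supported on $A+A$. We will often use, without comment, that $\h(X+Y)\geq\h(X)$.

\begin{definition}[Convex Coset Progression]\label{defprog}
A convex coset progression of dimension $r\geq0$ is a set $H+\phi(\Z^r\cap Q)$, where $H$ is a subgroup of $G$, the map $\phi:\Z^r\to G$ is a homomorphism, and $Q=-Q$ is a convex body in $\R^r$.
\end{definition}

\begin{definition}[Spectrum, Bohr Set]
For a random variable $Y$, a set of characters $\Gamma\subseteq\hat G$, and $\rho\geq0$, put
\begin{align*}
\Spec(Y)&=\{\gamma\in\hat G:|\hat{p_Y}(\gamma)|\geq 1/2\},\\
B(\Gamma,\rho)&=\{x\in G:|\arg\gamma(x)|\leq\rho\text{ for every }\gamma\in\Gamma\},
\end{align*}
where $\arg$ takes values in $(-\pi,\pi]$.
\end{definition}

\subsection{Outline of Proof}

\textbf{Part 1: Entropy.} We want a random variable $X$ on $A$ which has large entropy, but whose iterated sums do not have much more. We find it by minimizing the following quantity.

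\begin{definition}[$\tau$ Functional]\label{deftau}
Given $0<\eta\leq1$, and any random variables $X,Y$, set
\[\tau[X;Y]=\h(X+Y)-\frac{1+\eta}{2}\bigl(\h(X)+\h(Y)\bigr).\]
\end{definition}

For $\eta=0$ this would be an entropic doubling constant, and point masses would minimize it. The extra weight $\eta$ rewards large entropy. The important feature of $\tau$ is that it involves only the entropies of $X$, $Y$, and $X+Y$, so that the chain rule can be applied to the whole functional at once. In Section \ref{entropysection} this gives the following.

\begin{proposition}\label{slowgrowth}
For each $0<\eta\leq1$ there is a random variable $X$ supported on $A$ such that
\[\h(X)\geq-\eta^{-1}\log K\qquad\text{and}\qquad \h(U+2^jX)\leq\eta^{-1}(1+\eta)^{j+2}\log K\]
for all integers $j\geq0$.
\end{proposition}

\textbf{Part 2: Fourier Analysis.} If the sums of $X$ grow slowly, then some sum $Y=nX$ is barely changed by adding one more copy of $X$. It follows that even a Bohr set of small radius on $\Spec(Y)$ is large. Slow growth also bounds the Bohr set of radius $1$ from above, and comparing the two sizes bounds the dimension. This is carried out in Section \ref{fouriersection}.

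\begin{proposition}\label{structure}
Let $d\geq100$ be an integer and let $D=\frac14d\log d$. Suppose that $X$ is supported on $A$, and that
\[\h(X)\geq-D\qquad\text{and}\qquad\h(U+d^{10}X)\leq D.\]
Then $A$ lies in a union of at most $4Ke^{-2\h(X)}$ translates of a convex coset progression $M$ with $\dim M\leq d$ and $|M|\leq d^d|A|$.
\end{proposition}

To deduce the theorem, we only have to choose $\eta$.

\begin{proof}[Proof of Theorem \ref{main} from Propositions \ref{slowgrowth} and \ref{structure}]
Note that $d\geq100$. Let $j$ be the least integer with $2^j\geq d^{10}$, so that $5\leq j\leq15\log d$. Take $X$ from Proposition \ref{slowgrowth} with $\eta=1/j$. Since $(1+\eta)^{j+2}\leq e(6/5)^2<4$, we have
\[\h(X)\geq-j\log K\qquad\text{and}\qquad\h(U+d^{10}X)\leq4j\log K.\]
Moreover $4j\log K\leq60\log d\log K\leq\frac14d\log d=D$. Hence Proposition \ref{structure} applies, and the number of translates is at most $4K^{2j+1}\leq4e^D\leq d^d$.
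\end{proof}

\section{Finding a Random Variable with Slow Growth}\label{entropysection}

Here we prove Proposition \ref{slowgrowth}. The functional $\tau$ is continuous on the compact set of pairs of probability distributions on $A$, so it attains a minimum there. We call a pair attaining this minimum a \textit{minimizer}. Adding a minimizer to any other pair cannot increase $\tau$:

\begin{lemma}\label{monotone}
If $(X,Y)$ is a minimizer, then for all random variables $X',Y'$, not necessarily supported on $A$,
\[\tau[X+X';Y+Y']\leq\tau[X';Y'].\]
\end{lemma}

\begin{proof}
Take $X,X',Y,Y'$ independent. Let $X_s$ be $X$ conditioned on $X+X'=s$, and let $Y_t$ be $Y$ conditioned on $Y+Y'=t$. Below, $s$ and $t$ are drawn independently from the distributions of $X+X'$ and $Y+Y'$. The pairs $(X,X')$ and $(X+X',X)$ determine each other, and likewise for $Y$, so the chain rule gives
\begin{align}
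\h(X)+\h(X')&=\h(X+X')+\E_s\h(X_s),\label{chainX}\\
\h(Y)+\h(Y')&=\h(Y+Y')+\E_t\h(Y_t).\label{chainY}
\end{align}
In the same way, with $W=X+X'+Y+Y'$,
\[\bbH(X+Y)+\bbH(X'+Y')=\bbH(W)+\bbH(X+Y\mid W).\]
The last term can only decrease if we condition on the pair $(X+X',Y+Y')$, which determines $W$. Given that this pair equals $(s,t)$, the variables $X$ and $Y$ are independent, with the distributions of $X_s$ and $Y_t$. Therefore
\begin{equation}\label{chainXY}
\h(X+Y)+\h(X'+Y')\geq\h(W)+\E_{s,t}\h(X_s+Y_t).
\end{equation}
Subtracting $(1+\eta)/2$ times the sum of \eqref{chainX} and \eqref{chainY} from \eqref{chainXY} yields
\[\tau[X;Y]+\tau[X';Y']\geq\tau[X+X';Y+Y']+\E_{s,t}\tau[X_s;Y_t].\]
Each $X_s$ and $Y_t$ is supported on $A$, so $\tau[X_s;Y_t]\geq\tau[X;Y]$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{slowgrowth}]
Let $(X,Y)$ be a minimizer. Then $(Y,X)$ is one too, so we may assume $\h(X)\geq\h(Y)$. The first claim follows from
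\[-\eta\h(X)=\h(X)-(1+\eta)\h(X)\leq\tau[X;Y]\leq\tau[U;U]\leq\log K.\]

For the second, put $Z=X+Y$ and $a_j=\h(U+2^jZ)$. Starting from the pair $(U,U)$, add each of the minimizers $(X,Y)$ and $(Y,X)$ a total of $2^j$ times. By Lemma \ref{monotone},
\[a_{j+1}-(1+\eta)a_j\leq\tau[U+2^jZ;U+2^jZ]\leq\tau[U;U]\leq\log K.\]
To start the recurrence, add $(X,Y)$ just once. Since $U+X$ and $U+Y$ are supported on $A+A$, this gives
\[a_0-(1+\eta)\log K\leq\tau[U+X;U+Y]\leq\tau[U;U]\leq\log K.\]
Consequently
\[\h(U+2^jX)\leq a_j\leq\sum_{i=0}^{j+1}(1+\eta)^i\log K\leq\eta^{-1}(1+\eta)^{j+2}\log K.\qedhere\]
\end{proof}

\section{Structure from Slow Growth}\label{fouriersection}

Proposition \ref{structure} rests on three lemmas about Bohr sets. The first is a lower bound for a Bohr set of small radius. The use of Pinsker's inequality to find almost-periods is taken from \cite[Proposition 4.2]{Rag}; see also \cite{GMT}.

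\begin{lemma}\label{lower}
Let $X$ be supported on $A$, let $\epsilon>0$, and suppose that $\bbH(X+Y)-\bbH(Y)\leq\epsilon^2$. Then some $S\subseteq A$ satisfies
\[|S|\geq\tfrac14e^{2\h(X)}|A|\qquad\text{and}\qquad S-S\subseteq B(\Spec(Y),4\pi\epsilon).\]
\end{lemma}

\begin{proof}
We apply Pinsker's inequality and then expand the divergences, using $p_{X+Y}=\sum_xp_X(x)p_{x+Y}$. With $x$ running over $\supp X$, we get
\[\sum_xp_X(x)\|p_{x+Y}-p_{X+Y}\|_1^2\leq2\sum_xp_X(x)\DKL(p_{x+Y}\|p_{X+Y})=2\bigl(\bbH(X+Y)-\bbH(Y)\bigr)\leq2\epsilon^2.\]
Let $S=\{x\in A:\|p_{x+Y}-p_{X+Y}\|_1\leq2\epsilon\}$ and $\theta=\P(X\in S)$. Markov's inequality gives $\theta\geq1/2$. Conditioning on whether $X\in S$, we have
\[\bbH(X)\leq\log2+\theta\log|S|+(1-\theta)\log|A|\leq\log2+\tfrac12\log|S|+\tfrac12\log|A|,\]
which rearranges to the bound on $|S|$. Finally, if $x,x'\in S$ and $\gamma\in\Spec(Y)$, then
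\[\tfrac12|\gamma(x-x')-1|\leq|\hat{p_{x+Y}}(\gamma)-\hat{p_{x'+Y}}(\gamma)|\leq\|p_{x+Y}-p_{x'+Y}\|_1\leq4\epsilon.\]
Since $|\arg z|\leq\frac\pi2|z-1|$ on the unit circle, $|\arg\gamma(x-x')|\leq4\pi\epsilon$.
\end{proof}

The second lemma is an upper bound for the Bohr set of radius $1$. It corresponds to \cite[Proposition 4.3]{Rag}, and we prove it by Bogolyubov's classical argument.

\begin{lemma}\label{upper}
Suppose that $\h(U+mY)\leq D$, where $D\geq0$ and $m\geq D+2$ is an integer. Then $|B(\Spec(Y),1)|\leq4e^D|A|$.
\end{lemma}

\begin{proof}
Write $\Gamma=\Spec(Y)$, and let $q$ be the distribution of the difference of two independent copies of $U+mY$. Then $\hat q=|\hat{p_U}|^2|\hat{p_Y}|^{2m}\geq0$, and by \eqref{jensen},
\[\int_{\hat G}\hat q=q(0)=\sum_xp_{U+mY}(x)^2\geq\frac{e^{-D}}{|A|}.\]
Little of this integral comes from outside $\Gamma$, because Plancherel's identity gives
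\[\int_{\hat G\setminus\Gamma}\hat q\leq4^{-m}\int_{\hat G}|\hat{p_U}|^2=\frac{4^{-m}}{|A|}\leq\frac{q(0)}6.\]
Let $x\in B(\Gamma,1)$. Then $\Re\gamma(x)\geq\cos1>1/2$ for $\gamma\in\Gamma$, so
\[q(x)=\int_{\hat G}\hat q(\gamma)\,\Re\gamma(x)\,d\gamma\geq\frac12\cdot\frac{5q(0)}6-\frac{q(0)}6=\frac{q(0)}4.\]
As $q$ has total mass $1$, there are at most $4/q(0)\leq4e^D|A|$ such $x$.
\end{proof}

The third lemma recognizes a Bohr set as a progression. It is a variant of a result of Sanders \cite[Section 11]{S13}, whose hypothesis has $2^d$ where ours has $d^d$ and compares radii that are closer together. As there, we use Ruzsa's embedding \cite{Ruzsa94} of a Bohr set into a lattice. We bound the dimension by Auerbach's device of choosing a basis of maximal determinant.

\begin{lemma}\label{lattice}
Let $\Gamma\subseteq\hat G$ be nonempty, let $d$ be a positive integer, and let $\delta=1/(3d^2)$. If $B(\Gamma,1)$ is finite and $|B(\Gamma,1)|<d^d|B(\Gamma,\delta)|$, then $B(\Gamma,\delta)$ is a convex coset progression of dimension less than $d$.
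\end{lemma}

\begin{proof}
Let $H$ be the finite subgroup $B(\Gamma,0)$. Let $\Lambda$ be the additive group of bounded functions $v:\Gamma\to\R$ for which there is an $x\in G$ with $\gamma(x)=e^{iv(\gamma)}$ for all $\gamma\in\Gamma$. Such an $x$ is unique modulo $H$, so $v\mapsto x+H$ defines a homomorphism $\psi:\Lambda\to G/H$. For $\rho\leq1$, it maps
\[\Lambda_\rho=\{v\in\Lambda:\|v\|_\infty\leq\rho\}\]
bijectively onto $B(\Gamma,\rho)/H$, with inverse $x+H\mapsto(\arg\gamma(x))_{\gamma\in\Gamma}$. Thus $\Lambda_1$ is finite and $|\Lambda_1|<d^d|\Lambda_\delta|$.

Let $V$ be the real span of the finite set $\Lambda_\delta$, and let $r=\dim V$. The group $\Lambda\cap V$ spans $V$, and it is discrete because $\Lambda_1$ is finite. It is therefore a lattice, and we may identify $V$ with $\R^r$ so that $\Lambda\cap V=\Z^r$. Since $\Z^r$ is free, the restriction of $\psi$ to it lifts to a homomorphism $\phi:\Z^r\to G$. The symmetric convex body $Q=\{v\in V:\|v\|_\infty\leq\delta\}$ has $\Z^r\cap Q=\Lambda_\delta$, and so
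\[B(\Gamma,\delta)=H+\phi(\Z^r\cap Q).\]

Suppose that $r\geq d$. Choose $v_1,\dots,v_r\in\Lambda_\delta$ with $|\det(v_1,\dots,v_r)|$ as large as possible. These vectors form a basis of $V$, and by Cramer's rule every element of $\Lambda_\delta$ has all its coordinates in $[-1,1]$ with respect to this basis. Hence the $d^d$ sets
\[\Lambda_\delta+3(n_1v_1+\dots+n_dv_d),\qquad n_1,\dots,n_d\in\{0,1,\dots,d-1\},\]
are pairwise disjoint. They all lie in $\Lambda_1$, since $(1+3d(d-1))\delta\leq1$. This contradicts $|\Lambda_1|<d^d|\Lambda_\delta|$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{structure}]
The hypotheses give $\bbH((d^8+1)X)-\bbH(X)\leq2D\leq d^2$. By the pigeonhole principle there is an integer $1\leq n\leq d^8$ for which $Y=nX$ satisfies
\[\bbH(X+Y)-\bbH(Y)\leq d^{-6}.\]
Put $\Gamma=\Spec(Y)$, which contains the trivial character, and $M=B(\Gamma,1/(3d^2))$.

Apply Lemma \ref{lower} with $\epsilon=d^{-3}$. As $4\pi d^{-3}\leq1/(3d^2)$, we obtain $S\subseteq A$ with $S-S\subseteq M$ and
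\[|M|\geq|S|\geq\tfrac14e^{2\h(X)}|A|\geq\tfrac14e^{-2D}|A|.\]
Next apply Lemma \ref{upper} with $m=d^2$, which is allowed since $mn\leq d^{10}$ and $m\geq D+2$. It gives
\[|M|\leq|B(\Gamma,1)|\leq4e^D|A|\leq d^d|A|.\]
Together these show that $|B(\Gamma,1)|/|M|\leq16e^{3D}<e^{4D}=d^d$. By Lemma \ref{lattice}, $M$ is a convex coset progression of dimension less than $d$.

We finish with Ruzsa's covering argument \cite{Ruzsa99}. Let $T\subseteq A$ be maximal such that the sets $t+S$, $t\in T$, are pairwise disjoint. These sets lie in $A+A$, so $|T|\leq K|A|/|S|\leq4Ke^{-2\h(X)}$. By maximality, $A\subseteq T+S-S\subseteq T+M$.
\end{proof}

This completes the proof of Theorem \ref{main}, and hence of Theorem \ref{Ragthm}.

\section{Limits of the Method}

Theorem \ref{main} has the dimension predicted by the Polynomial Freiman-Ruzsa conjecture, but its other two bounds are $d^d$ where the conjecture asks for $e^{O(d)}$. The loss arises because the Fourier step needs sums of $d^{O(1)}$ copies of $X$, and each of the $O(\log d)$ doublings needed to reach them may add $\log K$ to the entropy. The discrete Gaussians discussed in \cite[Section 5]{Rag} are an obstacle to our argument just as they are to his.

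If we hold $\eta$ fixed, the number of translates becomes polynomial in $K$, at some cost in the other two bounds.

\begin{proposition}
Let $0<\epsilon\leq1$ and $L=\log(3K)$. Then $A$ lies in a union of at most $4K^{1+90/\epsilon}$ translates of a convex coset progression of dimension $O_\epsilon(L^{1+\epsilon})$ and size at most $\exp(O_\epsilon(L^{1+\epsilon}))|A|$.
\end{proposition}

\begin{proof}
Take $\eta=\epsilon/45$, and let $d$ be the least positive integer with $d^{1-\epsilon/3}\geq4L/\eta$. Then $d\geq100$ and $d=O_\epsilon(L^{1+\epsilon/2})$. The least $j$ with $2^j\geq d^{10}$ is at most $15\log d$, so
\[\eta^{-1}(1+\eta)^{j+2}\log K\leq4\eta^{-1}d^{\epsilon/3}L\leq d\leq\tfrac14d\log d.\]
Hence the variable $X$ of Proposition \ref{slowgrowth} satisfies the hypotheses of Proposition \ref{structure}. It remains to note that $4Ke^{-2\h(X)}\leq4K^{1+2/\eta}$ and $d\log d=O_\epsilon(L^{1+\epsilon})$.
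\end{proof}

\begin{appendices}
\section{Standard Facts on Entropy and Fourier Analysis}\label{facts}

\textbf{Entropy} (see \cite[Chapter 2 and Lemma 11.6.1]{CT}). Here random variables may take values in any set. We put $\bbH(X)=-\sum_xp_X(x)\log p_X(x)$ and $\bbH(X\mid T)=\sum_tp_T(t)\bbH(X\mid T=t)$, with terms of probability zero omitted. Jensen's inequality gives
\begin{equation}\label{jensen}
-\log\sum_xp_X(x)^2\leq\bbH(X)\leq\log|\supp X|.
\end{equation}
The chain rule states that $\bbH(X,T)=\bbH(T)+\bbH(X\mid T)$, and this equals $\bbH(T)+\bbH(X)$ when $X$ and $T$ are independent. Further conditioning cannot increase entropy: $\bbH(X\mid T)\leq\bbH(X\mid g(T))$ for every function $g$. In particular, independent $G$-valued variables satisfy $\bbH(X+Y)\geq\bbH(X+Y\mid Y)=\bbH(X)$.

For probability distributions $p,q$ with $\supp p\subseteq\supp q$, the Kullback-Leibler divergence is $\DKL(p\|q)=\sum_xp(x)\log(p(x)/q(x))$. Pinsker's inequality states that $\|p-q\|_1^2\leq2\DKL(p\|q)$.

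\medskip
\noindent\textbf{Fourier analysis} (see \cite[Chapter 1]{Rudin}). The homomorphisms from the discrete group $G$ to the unit circle form a compact group $\hat G$, which we equip with its Haar probability measure. For finitely supported $g:G\to\mathbb{C}$, put $\hat g(\gamma)=\sum_xg(x)\overline{\gamma(x)}$. Then $|\hat g(\gamma)|\leq\|g\|_1$, and $\hat{p_{X+Y}}=\hat{p_X}\,\hat{p_Y}$ for independent $X,Y$. The inversion formula and Plancherel's identity read
\[g(x)=\int_{\hat G}\hat g(\gamma)\gamma(x)\,d\gamma\qquad\text{and}\qquad\sum_x|g(x)|^2=\int_{\hat G}|\hat g(\gamma)|^2\,d\gamma.\]
\end{appendices}

\end{document}
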